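# Irreducible hyperfinite subfactors of every large index

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real number $\lambda\ge 10^4$ we construct an irreducible subfactor of the hyperfinite II$_1$ factor with index $\lambda$ and Temperley–Lieb–Jones standard invariant. This answers Jones's 1983 problem on the indices of irreducible hyperfinite subfactors outside a bounded interval. The main step is an explicit biunitary connection on an infinite graph, whose entries are band operators on systems of intervals of the real line.

## 1. Introduction

Let $R$ be the hyperfinite II$_1$ factor, and let $\mathcal C(R)$ be the set of finite indices of subfactors $N\subset R$ with $N'\cap R=\mathbb C$. Jones [J] determined the possible indices below $4$ and realized every number above $4$ by a *reducible* subfactor of $R$. He asked for a description of $\mathcal C(R)$ [J, Problem 1]. The problem has remained open; see [P2, 6.2.1] and [K].

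The same question arises in the quantum graph theory of Brannan and Hernández Palomares [BH]. There a subfactor is a complete quantum graph, and its index is the number of vertices. Their Frucht theorem uses hyperfinite subfactors of finite depth. For quantum graphs of arbitrary real size they appeal to non-hyperfinite subfactors with principal graph $A_\infty$. Whether such subfactors can be found in $R$ is a sharper form of Jones's problem [P2, 6.3.2].

**Previous results.** Without hyperfiniteness, every index above $4$ occurs with Temperley–Lieb–Jones (TLJ) standard invariant. This is due to Popa [P1], and Shlyakhtenko and Ueda [SU] obtained such subfactors in $L(\mathbb F_\infty)$. For $R$, the known values above $4$ include the following.

* Indices coming from finite-depth subfactors and finite-dimensional commuting squares, such as those of Wenzl [W] and Goodman–de la Harpe–Jones [GHJ].
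* Ocneanu's value $\|E_{10}\|^2$ and the families in Schou's thesis [Sch], some of which use infinite graphs.
* Bisch's value $9/2$ [Bi] and further rational values of Stojanovic [St].

Recently, Bisch and Cáceres [BC] obtained hyperfinite TLJ subfactors at all finite-depth indices in $(4,3+\sqrt5]$, and Kitamura [K] obtained them at every integer index $\ge4$. Further TLJ examples are identified in [BN, N, NP]. To my knowledge, every number previously known to lie in $\mathcal C(R)$ is algebraic, and it was not known whether $\mathcal C(R)$ is uncountable.

**Theorem.** *For every real $\lambda\ge10^4$ there is an inclusion $M_0\subset M_1$ of hyperfinite II$_1$ factors of index $\lambda$ whose Jones tower satisfies*
$$M_0'\cap M_k=\operatorname{Alg}(1,\mathsf e_1,\dots,\mathsf e_{k-1})\qquad(k\ge1),$$
*where the $\mathsf e_j$ are the Jones projections. Thus the inclusion is irreducible with principal graph $A_\infty$, and*
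$$[10^4,\infty)\subset\mathcal C(R).$$

By taking tensor products, every McDuff II$_1$ factor has irreducible subfactors of all indices $\ge 10^4$. In the language of [BH], the complete TLJ quantum graph on $\lambda$ vertices has a model over $R$ for every real $\lambda\ge10^4$.

The constant $10^4$ is not optimized, and we do not determine $\mathcal C(R)\cap(4,10^4)$. Popa [P2] conjectures that $\mathcal C(R)$ consists of squared norms of graphs. This would rule out any half-line starting below $2+\sqrt5$.

**Method.** Put $\delta=\sqrt\lambda$. Section 2 turns a connection with operator entries into a subfactor and computes its higher relative commutants. It adapts Ocneanu's construction and compactness theorem [EK]; for infinite graphs compare [Sch]. Section 3 encodes $\delta$ as the eigenvalue of a ray with many loops.

Sections 4 and 5 contain the main new idea. We construct a connection on this graph that joins every vertex to every other. Its multiplicities are densities of lattices in $\mathbb R$, so they satisfy no integrality condition. The loops supply the room needed to make it biunitary.

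Section 6 shows that the standard invariant is TLJ. Two devices used there have precedents: finite-dimensional representations of $O_\ell^+$ are used to obtain TLJ invariants in [K], and direct sums of commuting squares are used to intersect invariants in [N].

We write $[\mathcal S]$ for $1$ if the statement $\mathcal S$ holds and for $0$ otherwise. We write $\{x\}\in[0,1)$ for the fractional part of a real number $x$.

## 2. From connections to subfactors

Let $\Gamma$ be a locally finite graph with countable vertex set $V$. Each directed edge $e$ has a source $s(e)$, a target $t(e)$ and a reverse $\bar e$. A *loop* is an edge with $s(e)=t(e)$, and loops satisfy $\bar e=e$. Suppose that $\mu:V\to(0,\infty)$ satisfies
$$\sum_a\mu(a)^2=1,\qquad \sum_{s(e)=a}w(e)=\delta\quad(a\in V),\qquad\text{where } w(e)=\frac{\mu(t(e))}{\mu(s(e))}. \tag{2.1}$$
Let $(Q,\operatorname{Tr})$ be the hyperfinite II$_\infty$ factor.

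**Definition 2.1.** A *connection* on $\Gamma$ consists of mutually orthogonal projections $p_{ab}\in Q$, for $a,b\in V$, and elements $u_{e,f}\in p_{s(e)s(f)}\,Q\,p_{t(e)t(f)}$, for edges $e,f$, with the following properties.

**(C1)** $\sum_a\mu(a)\operatorname{Tr}(p_{ab})=\mu(b)$ and $\sum_b\operatorname{Tr}(p_{ab})\mu(b)=\mu(a)$.

**(C2)** For all $a,b\in V$,
$$\sum_{s(e)=a}u_{e,f}u_{e,f'}^*=[f=f']\,p_{a,s(f)}\qquad\text{if } t(f)=t(f')=b,$$
$$\sum_{t(f)=b}u_{e,f}^*u_{e',f}=[e=e']\,p_{t(e),b}\qquad\text{if } s(e)=s(e')=a.$$

**(C3)** $\sqrt{w(e)}\,u_{\bar e,\bar f}=\sqrt{w(f)}\,u_{e,f}^*$.

We may construct a connection in any von Neumann algebra with a trace-preserving, possibly nonunital, embedding in $Q$. For example, the *trivial connection* in $B(\ell^2V)$ is given in terms of matrix units by
$$p_{ab}=[a=b]E_{aa},\qquad u_{e,f}=[e=f]E_{s(e)t(e)}.$$
Given countably many connections $u^{(j)}$, choose nonzero projections $r_j\in R$ with sum $1$. Then $\sum_jp^{(j)}_{ab}\otimes r_j$ and $\sum_ju^{(j)}_{e,f}\otimes r_j$ form a connection in $Q\mathbin{\bar\otimes}R\cong Q$. We call it a *convex combination* of the $u^{(j)}$.

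For paths $\gamma=e_1\cdots e_k$ and $\gamma'=f_1\cdots f_k$, put $u_{\gamma,\gamma'}=u_{e_1,f_1}\cdots u_{e_k,f_k}$. For $k=0$ put $u_{a,b}=p_{ab}$. Let $U_k^{ab}$ be the finite matrix with columns indexed by the $\gamma$ starting at $a$, rows indexed by the $\gamma'$ ending at $b$, and entries $u_{\gamma,\gamma'}$. Applying (C2) $k$ times gives
$$U_k^{ab}(U_k^{ab})^*=\operatorname{diag}_{\gamma'}(p_{a,s(\gamma')}),\qquad (U_k^{ab})^*U_k^{ab}=\operatorname{diag}_{\gamma}(p_{t(\gamma),b}). \tag{2.2}$$

Let $G_k$ be the algebra of bounded scalar matrices $y=(y_{\gamma\eta})$, indexed by paths of length $k$, such that $y_{\gamma\eta}=0$ unless $\gamma$ and $\eta$ have the same source and the same target. Call $y$ *flat* if $U_k^{ab}y=yU_k^{ab}$ for all $a,b$, that is,
$$\sum_\eta u_{\eta,\gamma'}\,y_{\eta\gamma}=\sum_{\eta'}y_{\gamma'\eta'}\,u_{\gamma,\eta'}\qquad\text{for all }\gamma,\gamma'. \tag{2.3}$$
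Every element is flat for the trivial connection. An element is flat for a convex combination exactly when it is flat for each constituent.

Embed $G_k$ in $G_{k+1}$ by
$$\iota(y)_{\gamma e,\eta f}=[e=f]\,y_{\gamma\eta}. \tag{2.4}$$
For $k\geq1$, let $\mathsf e_k\in G_{k+1}$ be the projection whose nonzero entries are
$$(\mathsf e_k)_{\gamma e\bar e,\;\gamma f\bar f}=\delta^{-1}\sqrt{w(e)w(f)},$$
where $\gamma$ has length $k-1$.

**Proposition 2.2.** *Suppose that the only flat elements of $G_0$ and $G_1$ for a given connection are scalars. Then there is an irreducible inclusion $M_0\subset M_1$ of hyperfinite II$_1$ factors of index $\delta^2$ such that, in its Jones tower, $M_0'\cap M_k$ is the algebra of flat elements of $G_k$ and the Jones projections are the $\mathsf e_k$.*

*Proof.* Replace the connection by its convex combination with the trivial connection, with weights $1/2,1/2$. This does not change the flat elements.

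*Step 1: the rows.* Let $B_n=Q^{\bar\otimes(n+1)}$. Choose orthogonal projections $q_a^0\in B_0$ of trace $\mu(a)$, and set
$$q_b^{n+1}=\sum_aq_a^n\otimes p_{ab}.$$
For each $n$ these projections are orthogonal, and $\operatorname{Tr}(q_a^n)=\mu(a)$ by (C1).

Let $A_{k,n}$ be the algebra of bounded matrices $x=(x_{\gamma\eta})$, indexed by paths of length $k$, such that $x_{\gamma\eta}\in q^n_{s(\gamma)}B_nq^n_{s(\eta)}$ and $x_{\gamma\eta}=0$ unless $t(\gamma)=t(\eta)$. It is a direct sum, indexed by $V$, of hyperfinite II$_1$ factors. By (2.1),
$$\tau(x)=\delta^{-k}\sum_\gamma\mu(t(\gamma))\operatorname{Tr}(x_{\gamma\gamma})$$
is a faithful normal tracial state. Formula (2.4) gives a trace-preserving inclusion $\iota:A_{k,n}\to A_{k+1,n}$, with conditional expectation
$$E(x)_{\gamma\eta}=\delta^{-1}\sum_{s(e)=t(\gamma)}w(e)\,x_{\gamma e,\eta e}\qquad (t(\gamma)=t(\eta)).$$

For $y\in G_k$ put $y^{(n)}=(y_{\gamma\eta}q^n_{s(\gamma)})$. Since $B_n$ is a factor, $y\mapsto y^{(n)}$ identifies $G_k$ with $A_{0,n}'\cap A_{k,n}$. The resulting trace on $G_k$ does not depend on $n$. Writing $\mathsf e_k$ for $\mathsf e_k^{(n)}$, matrix multiplication gives
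$$\mathsf e_kx\mathsf e_k=E(x)\mathsf e_k\ \ (x\in A_{k,n}),\qquad E(\mathsf e_k)=\delta^{-2},\qquad A_{k+1,n}=\overline{\operatorname{span}}^{\,w}A_{k,n}\mathsf e_kA_{k,n}. \tag{2.5}$$
For the last identity, let $x$ have a single entry at $(\xi,\gamma e)$ and let $x'$ have a single entry at $(\gamma f,\xi')$. Then $x\mathsf e_kx'$ has a single entry at $(\xi\bar e,\xi'\bar f)$, equal to a positive multiple of the product of the two entries. Such products span a weakly dense subspace of $q^n_{s(\xi)}B_nq^n_{s(\xi')}$.

*Step 2: the columns.* Define $\Phi:A_{k,n}\to A_{k,n+1}$ by
$$\Phi(x)_{\gamma'\eta'}=\sum_{\gamma,\eta}x_{\gamma\eta}\otimes u_{\gamma,\gamma'}u_{\eta,\eta'}^*\qquad(t(\gamma')=t(\eta')).$$
The component of $\Phi(x)$ at a vertex $b$ is obtained by conjugating $(x_{\gamma\eta}\otimes p_{t(\gamma),b})$ by the partial isometry $\sum_aq_a^n\otimes U_k^{ab}$. By (2.2), this partial isometry has initial projection $\operatorname{diag}(q^n_{s(\gamma)}\otimes p_{t(\gamma),b})$ and final projection $\operatorname{diag}(q^{n+1}_{s(\gamma')})$. Hence $\Phi$ is a normal unital $*$-homomorphism. It preserves $\tau$ by (C1), and $\Phi\iota=\iota\Phi$ by (C2).

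An element $y\in G_k$ commutes with both projections in (2.2). It follows that
$$\Phi(y^{(n)})=y^{(n+1)}\iff y\text{ is flat}. \tag{2.6}$$
For a path $ff'$, conditions (C3) and (C2) give
$$\sum_{s(e)=a}\sqrt{w(e)}\,u_{e,f}u_{\bar e,f'}=\sqrt{w(\bar f')}\sum_{s(e)=a}u_{e,f}u_{e,\bar f'}^*=[f'=\bar f]\sqrt{w(f)}\,p_{a,s(f)}.$$
Together with (2.2), this shows that $\Phi(\mathsf e_k)=\mathsf e_k$. Applying $\Phi$ to the first identity of (2.5), and using the second to cancel $\mathsf e_k$, we obtain $\Phi E=E\Phi$.

Let $M_k$ be the tracial von Neumann completion of the inductive limit of the $A_{k,n}$ along $\Phi$. It is hyperfinite, with separable predual. The identities (2.5) pass to the tower $M_0\subset M_1\subset\cdots$.

Consequently $x\mapsto\delta x\mathsf e_k$ is a unitary from $L^2(M_k)$ onto $L^2(M_{k+1})\mathsf e_k$. It identifies the left action of $M_{k+1}$ with the basic construction of $M_{k-1}\subset M_k$, and $\mathsf e_k$ with the Jones projection. This action is faithful because $\mathsf e_k$ has central support $1$.

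*Step 3: relative commutants.* Let $F_n:M_k\to A_{k,n}$ be the trace-preserving expectation. It maps $A_{0,n+1}'\cap A_{k,n+1}$ into $A_{0,n}'\cap A_{k,n}$. So there is a $\|\cdot\|_2$-contraction $\Theta$ of $G_k$ with $F_n(z^{(n+1)})=(\Theta z)^{(n)}$. Explicitly,
$$\tau(y^*\Theta z)=\delta^{-k}\sum_{a,b}\mu(a)\mu(b)\operatorname{Tr}\big(U_k^{ab}\,y^*\,(U_k^{ab})^*z\big),$$
where $\operatorname{Tr}$ includes the matrix trace. Thus $\Theta$ is independent of $n$, depends affinely on the connection, and is the identity for the trivial connection. Our initial replacement therefore gives $\Theta=(1+\Theta_0)/2$ for a contraction $\Theta_0$. The binomial theorem yields
$$\|(1-\Theta)\Theta^m\|\le2^{-m}\binom m{\lfloor m/2\rfloor}\longrightarrow0 .$$

Let $x\in M_0'\cap M_k$, and write $F_n(x)=y_n^{(n)}$ with $y_n\in G_k$. Then $y_n=\Theta^my_{n+m}$ and $\|y_{n+m}\|_2\le\|x\|_2$. Letting $m\to\infty$ gives $\Theta y_n=y_n$, so all the $y_n$ equal one element $y$. In particular $\|F_n(x)\|_2$ is constant, and hence $x=F_n(x)$ for all $n$. By (2.6), $y$ is flat. Conversely, a flat $y$ commutes with every $A_{0,n}$ by (2.6), and hence with $M_0$.

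The hypothesis now says that $M_0$ is a factor and $M_0'\cap M_1=\mathbb C$. So $M_1$ is also a factor, and $[M_1:M_0]=\tau(\mathsf e_1)^{-1}=\delta^2$. ∎

## 3. The graph

From now on fix $\delta\ge100$, and let $V=\{0,1,2,\dots\}$. Recursively define integers $\ell_a$ and numbers $r_a\in[\frac12,1)$ by
$$\delta=\ell_0+2r_0,\qquad \delta=\ell_a+2r_a+\frac2{r_{a-1}}\quad(a\ge1). \tag{3.1}$$
There is exactly one choice at each step. Since $\ell_a>\delta-6$, we have $\ell_a\ge95$.

The graph $\Gamma$ has $\ell_a$ loops at $a$ and two undirected edges between $a$ and $a+1$. Directed edges that are not loops will be called *links*. A link is *outward* if it goes from $a$ to $a+1$, and *inward* otherwise. At most two links of each kind start at any vertex.

Put $\mu(a+1)=r_a\mu(a)$. We claim that $\sup_ar_{a-1}r_a<1$. If $\delta$ is an integer, then every $r_a$ equals $\frac12$. If it is not, a subsequence with $r_{a-1}r_a\to1$ would give $\delta-\ell_a\to4$, which is impossible.

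Thus $\mu$ decays exponentially. Normalize it so that $\sum\mu(a)^2=1$. Then (2.1) holds by (3.1), and
$$\sum_a\mu(a)<\infty,\qquad w(e)\in[\tfrac12,1)\text{ for outward }e,\qquad w(e)\in(1,2]\text{ for inward }e. \tag{3.2}$$

## 4. A completion lemma

For two loops $e,f$, condition (C3) says that $u_{e,f}$ is self-adjoint. We will therefore need to complete some prescribed rows and columns to an orthogonal matrix, subject to a symmetry condition. This section gives a way to do so. All Hilbert spaces in it are real, and integers are called *sites*.

A *tile* is an orthogonal map between finite-dimensional spaces,
$$T:K_*\oplus\bigoplus_{i\in S}K_i\longrightarrow L_*\oplus\bigoplus_{i\in S}L_i,$$
with the following two properties. Its *support* $S$ consists of at most three consecutive sites. For distinct $i,j\in S$, the block $T_{ji}:K_i\to L_j$ has rank at most one. Any of the summands may be zero. We call $K_*$ and $L_*$ the *external* spaces.

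If $i\ne j$ and $T_{ji}=\sqrt m\,\beta\alpha^*$, with unit vectors $\alpha\in K_i$ and $\beta\in L_j$, we say that $T$ has a *port* $(i\to j;m)$ of *mass* $m$. Ports of mass $0$ are ignored. The adjoint of a tile is a tile, whose ports have the same masses and the opposite directions.

A collection of ports is *balanced* if, for all $i\ne j$ and $0<m<1$, it contains equally many ports $(i\to j;m)$ and $(j\to i;m)$.

Consider a family of tiles in which each site lies in finitely many supports, and let $K,L$ be finite-dimensional spaces. A *placement* of the family in $(K,L)$ consists of isometric embeddings $\bigoplus_{i\in S}K_i\subset K$ and $\bigoplus_{i\in S}L_i\subset L$ for each tile. We require that distinct tiles with intersecting supports receive orthogonal subspaces, both in $K$ and in $L$.

Let $\mathcal E_{\rm in}$ be the direct sum of the spaces $K_*$ over all tiles, and let $\mathcal E_{\rm out}$ be the direct sum of the $L_*$. Using Hilbert–Schmidt norms, put
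$$\operatorname{in}(i)=\sum_T\|T_{i*}\|_{HS}^2,\qquad \operatorname{out}(i)=\sum_T\|T_{*i}\|_{HS}^2 .$$

**Lemma 4.1.** *Suppose that a family of tiles is placed in $(K,L)$, that its ports are balanced, and that*
$$\dim K+\operatorname{in}(i)=\dim L+\operatorname{out}(i)\qquad(i\in\mathbb Z). \tag{4.1}$$
*Then there is an orthogonal operator*
$$W:\mathcal E_{\rm in}\oplus(K\otimes\ell^2\mathbb Z)\longrightarrow\mathcal E_{\rm out}\oplus(L\otimes\ell^2\mathbb Z)$$
*that extends every tile, where $K_i$ and $L_i$ are identified with $K_i\otimes|i\rangle$ and $L_i\otimes|i\rangle$. Its blocks $W_{ji}:K\to L$, from site $i$ to site $j$, satisfy $W_{ji}=W_{ij}$ and vanish for $|i-j|>2$.*

*Proof.* Start with the orthogonal direct sum of all the tiles.

For each port $(i\to j;m)$ with vectors $\alpha,\beta$, reserve the input vector $\alpha\otimes|j\rangle$ and the output vector $\beta\otimes|i\rangle$. As the tile and the ordered pair $(i,j)\in S^2$ vary, the spaces $K_i\otimes|j\rangle$ are mutually orthogonal. Hence the reserved inputs are orthonormal, and orthogonal to the domains of all the tiles. The same holds for the outputs.

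If $m=1$, send $\alpha\otimes|j\rangle$ to $\beta\otimes|i\rangle$. By balance, the remaining ports can be arranged in pairs $(i\to j;m)$, $(j\to i;m)$. If their vectors are $\alpha,\beta$ and $\alpha',\beta'$, use the orthogonal map
$$\begin{aligned}\alpha\otimes|j\rangle&\longmapsto\sqrt m\;\beta\otimes|i\rangle+\sqrt{1-m}\;\beta'\otimes|j\rangle,\\ \alpha'\otimes|i\rangle&\longmapsto\sqrt m\;\beta'\otimes|j\rangle-\sqrt{1-m}\;\beta\otimes|i\rangle .\end{aligned}$$
Adding all these maps to the tiles gives a partial isometry $W^0$. The terms containing $\sqrt{1-m}$ do not change the site. So for $i\ne j$,
$$W^0_{ji}=\sum_T(T_{ji}+T_{ij})=W^0_{ij}.$$

The initial and final spaces of $W^0$ have the forms $\mathcal E_{\rm in}\oplus\bigoplus_iD_i\otimes|i\rangle$ and $\mathcal E_{\rm out}\oplus\bigoplus_iD_i'\otimes|i\rangle$. Taking the traces of the initial and final projections at site $i$ gives
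$$\dim D_i=\operatorname{out}(i)+\sum_j\|W^0_{ji}\|_{HS}^2,\qquad \dim D'_i=\operatorname{in}(i)+\sum_j\|W^0_{ij}\|_{HS}^2.$$
The two sums are equal, so (4.1) gives $\dim(K\ominus D_i)=\dim(L\ominus D_i')$. At each site, add any orthogonal map between these complements. This changes only the diagonal blocks and produces $W$. ∎

The next lemma reduces balance to a congruence modulo $\mathbb Z$.

**Lemma 4.2.** *Let $x_1,\dots,x_4,y_1,\dots,y_4\in[0,1]$ satisfy $\sum x_r\equiv\sum y_r\pmod{\mathbb Z}$. Then there are six tiles supported on $\{0,1,2\}$, each of size $3\times3$ and with zero external spaces, whose ports together with*
$$(0\to1;x_r),\quad(1\to0;y_r)\qquad(r=1,\dots,4)$$
*form a balanced collection.*

*Proof.* Given $x,y\in[0,1]$, put $z=\{y-x\}$ and $(d_0,d_1,d_2)=(1-y,x,z)$. The sum $d_0+d_1+d_2$ is $0$, $1$ or $2$. There is an orthogonal projection $\pi$ on $\mathbb R^3$ with diagonal $(d_0,d_1,d_2)$. In the three cases, take respectively $0$, the projection onto $(\sqrt{d_j})_j$, and the projection onto the orthogonal complement of $(\sqrt{1-d_j})_j$.

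Let $T(x,y)$ be the identity map of $\mathbb R^3$, regarded as a tile as follows: $K_0=\operatorname{ran}\pi$, $K_1=\ker\pi$, $K_2=0$, and $L_0,L_1,L_2$ are the coordinate axes. Its ports are
$$(0\to1;x),\qquad(1\to0;y),\qquad(0\to2;z),\qquad(1\to2;1-z).$$

Suppose that $m_1,m_2,n_1,n_2\in[0,1]$ and $m_1+m_2\equiv n_1+n_2$. Let $P(m_1,m_2\mid n_1,n_2)$ be the pair of tiles $T(m_1,n_1)$ and $T(n_2,m_2)^*$. They have the same value of $z$, so their ports involving site $2$ are balanced. Their other ports have masses $m_1,m_2$ in direction $0\to1$, and masses $n_1,n_2$ in direction $1\to0$.

Put $v=\{y_1+y_2-x_1\}$ and $v'=\{v+y_3-x_2\}$, and use the three pairs
$$P(y_1,y_2\mid x_1,v),\qquad P(v,y_3\mid x_2,v'),\qquad P(v',y_4\mid x_3,x_4).$$
The last pair exists by the hypothesis. Including the given ports, the masses in each direction between $0$ and $1$ are now $x_1,\dots,x_4,y_1,\dots,y_4,v,v'$. ∎

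## 5. A connection joining all vertices

At each vertex of $\Gamma$, choose two loops, call them *spare*, and number them $1$ and $2$.

**Proposition 5.1.** *There is a connection on $\Gamma$ with the following properties.*

1. *$\operatorname{Tr}(p_{ab})=\mu(a)\mu(b)$ for all $a,b$.*
2. *$u_{e,f}=0$ if both $e$ and $f$ are links.*
3. *If $e$ and $f$ are spare loops at $a$ and $b$ with the same number, then $u_{e,f}=p_{ab}$. All other entries involving a spare loop vanish.*

*Proof.* Put $\rho_{ab}=\mu(a)\mu(b)$. Let $\mathcal I_{ab}$ be the partition of $\mathbb R$ into the intervals
$$\big[\,i/\rho_{ab},\ (i+1)/\rho_{ab}\,\big),\qquad i\in\mathbb Z.$$
Let $H_{ab}=\ell^2(\mathcal I_{ab})$, and let $p_{ab}$ be the projection of $\bigoplus_{a,b}H_{ab}$ onto $H_{ab}$. We first construct real operators $u_{e,f}$ satisfying (C2) and (C3). The trace is introduced in the last step.

*Step 1: entries involving links.* Colour the undirected non-loop edges with four colours, so that edges sharing a vertex have different colours. Write $c(e)=c(\bar e)$ for the colour of a link. At every vertex $b$, choose $24$ distinct non-spare loops $g_b(c,n)$, indexed by a colour $c$ and by $n\in\mathbb Z/6$.

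Given two of our partitions, number the intervals of their common refinement consecutively by $\mathbb Z$, giving the number $0$ to the one that starts at $0$. For a nonempty intersection $I\cap J$, let $n(I,J)$ be its number modulo $6$.

Let $e$ be a link from $a$ to $a'$, and let $f$ be a loop at $b$. For intersecting $I\in\mathcal I_{ab}$ and $J\in\mathcal I_{a'b}$, set
$$\langle I|u_{e,f}|J\rangle=\big[f=g_b(c(e),n(I,J))\big]\sqrt{|I\cap J|/|J|}. \tag{5.1}$$
Let $e$ be a loop at $a$, and let $f$ be a link from $b'$ to $b$. For intersecting $I\in\mathcal I_{ab}$ and $J\in\mathcal I_{ab'}$, set
$$\langle J|u_{e,f}|I\rangle=\big[e=g_a(c(f),n(I,J))\big]\sqrt{|I\cap J|/|J|}. \tag{5.2}$$
Entries between disjoint intervals are zero. In (5.1) we have $w(e)=|I|/|J|$, and in (5.2) we have $w(f)=|J|/|I|$. Reversing the link exchanges the roles of $I$ and $J$, so these operators satisfy (C3).

Define the entries covered by properties 2 and 3 as stated there. It remains to choose self-adjoint operators $u_{e,f}$, for non-spare loops $e$ at $a$ and $f$ at $b$, so that (C2) holds at $(a,b)$. These choices are independent for different pairs $(a,b)$.

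Fix $(a,b)$, and identify the intervals $I_i\in\mathcal I_{ab}$ with the sites $i\in\mathbb Z$. Let $K$ and $L$ have as orthonormal bases the non-spare loops at $a$ and at $b$, respectively.

*Step 2: tiles for the prescribed rows and columns.* Let $e$ be a link starting at $a$, and let $J\in\mathcal I_{t(e),b}$. Formula (5.1) prescribes the corresponding column of $U_1^{ab}$ to be the unit vector
$$\xi_J=\sum_{i\in S}\sqrt{|I_i\cap J|/|J|}\;\;g_b(c(e),n(I_i,J))\otimes|i\rangle,$$
where $S$ is the set of sites meeting $J$. By (3.2):

* If $e$ is outward, each $J$ meets at most three sites, and each site meets at most two intervals $J$.
* If $e$ is inward, each $J$ meets at most two sites, and each site meets at most three intervals $J$.

Choose a *hub* $o\in S$, which must be the middle site if $|S|=3$. Define a tile with support $S$ as follows. The space $L_i$ is the line spanned by the $i$-th term of $\xi_J$, and $L_*=0$. On the input side,
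$$K_*=\mathbb R|J\rangle,\qquad K_o=\Big(\bigoplus_{i\in S}L_i\Big)\ominus\mathbb R\xi_J,\qquad K_i=0\quad(i\ne o).$$
The tile sends $|J\rangle$ to $\xi_J$ and is the inclusion on $K_o$. Its ports are
$$\big(o\to i;\ 1-|I_i\cap J|/|J|\big),\qquad i\in S\setminus\{o\}. \tag{5.3}$$
They all join adjacent sites. Call these tiles *column tiles*.

For a link $f$ ending at $b$, apply the same construction to $\bar f$ with $a$ and $b$ exchanged, and take adjoints. This gives *row tiles*, which encode (5.2). The external spaces of the whole family are
$$\mathcal E_{\rm in}=\bigoplus_{e\text{ link},\ s(e)=a}H_{t(e),b},\qquad \mathcal E_{\rm out}=\bigoplus_{f\text{ link},\ t(f)=b}H_{a,s(f)}.$$
At every site,
$$\operatorname{in}(i)=\sum_e\sum_J\frac{|I_i\cap J|}{|J|}=\sum_{e\text{ link},\ s(e)=a}w(e)=\delta-\ell_a .$$
Similarly $\operatorname{out}(i)=\delta-\ell_b$. Thus both sides of (4.1) equal $\delta-2$.

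*Step 3: balancing the ports.* Let $h=(i+1)/\rho_{ab}$ be the boundary point between sites $i$ and $i+1$. For a link $e$ starting at $a$, put $\theta_e=\{\rho_{t(e),b}\,h\}$.

If $\theta_e=0$, no tile belonging to $e$ has a port across $h$. Otherwise $h$ is interior to exactly one $J\in\mathcal I_{t(e),b}$, and the fraction of $J$ lying to the left of $h$ is $\theta_e$. By (5.3), the tile of $J$ has exactly one port across $h$. It is
$$(i\to i+1;\ \theta_e)\ \text{ if the hub is } i,\qquad (i+1\to i;\ 1-\theta_e)\ \text{ if the hub is }i+1.$$
Count rightward masses positively and leftward masses negatively. In every case, the contribution of $e$ is congruent to $\rho_{t(e),b}h$ modulo $\mathbb Z$. Row tiles have their directions reversed, so a link $f$ ending at $b$ contributes $-\rho_{a,s(f)}h$. The total signed mass across $h$ is therefore congruent to
$$\Big(\sum_e\rho_{t(e),b}-\sum_f\rho_{a,s(f)}\Big)h=\big((\delta-\ell_a)-(\delta-\ell_b)\big)\rho_{ab}h=(\ell_b-\ell_a)(i+1). \tag{5.4}$$
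This is an integer, whatever the value of $\delta$.

At most eight ports cross $h$. At most four of them come from tiles with three sites, because such tiles arise only when $e$ or $\bar f$ is outward. A tile with two sites crosses only one boundary point, and its hub can be chosen to give its port either direction. So we can choose all hubs in such a way that at most four ports cross each boundary point in each direction.

Pad these lists with ports of mass zero. By (5.4) and Lemma 4.2, six *auxiliary tiles* supported on $\{i,i+1,i+2\}$ balance them. Add such tiles for every $i$. The whole family is now balanced, and $\operatorname{in}$ and $\operatorname{out}$ are unchanged.

*Step 4: placement.* We describe the placement in $L$. The placement in $K$ is the same, with rows and columns exchanged.

* **Column tiles.** These already use the $24$ loops $g_b(c,n)$. Different links starting at $a$ have different colours. For a fixed link, the intervals $J$ meeting a given site together contain at most six consecutive intervals of the common refinement, by the bounds in Step 2. These have different numbers modulo $6$, which gives the required orthogonality.
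* **Row tiles.** Only their hub spaces lie in $L$. If $\bar f$ is outward, these have dimension at most two, and we alternate between two orthogonal planes as $J$ runs through its partition. If $\bar f$ is inward, they have dimension at most one, and we cycle through three orthogonal lines. Using separate subspaces for different links requires at most $2\cdot4+2\cdot3=14$ dimensions.
* **Auxiliary tiles.** The six tiles attached to $i$ need $18$ dimensions. Using three orthogonal subspaces, according to $i$ modulo $3$, requires $54$ dimensions.

The total is $24+14+54=92\le\ell_b-2=\dim L$. So a placement exists.

Apply Lemma 4.1. For non-spare loops $e$ at $a$ and $f$ at $b$, define
$$\langle I_j|u_{e,f}|I_i\rangle=\langle f,W_{ji}e\rangle .$$
These are real symmetric band matrices, so (C3) holds. Since $W$ extends the tiles, its external columns and rows are (5.1) and (5.2), and its block from $\mathcal E_{\rm in}$ to $\mathcal E_{\rm out}$ is zero. Hence $U_1^{ab}$ is the direct sum of $W$ and the identity on the spare loops. This proves (C2).

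*Step 5: the trace.* Complexify all spaces. For a nonempty finite set $F\subset V\times V$, consider the bounded operators on $\bigoplus_{(a,b)\in F}H_{ab}$ of *finite propagation*. This means that their entries between intervals $I$ and $J$ vanish when $\operatorname{dist}(I,J)$ is large enough. Let $\mathcal A_F$ be their norm closure.

Order the intervals by their left endpoints, breaking ties arbitrarily. This identifies the operators of finite propagation with the band operators on $\ell^2\mathbb Z$. So $\mathcal A_F\cong\ell^\infty(\mathbb Z)\rtimes_r\mathbb Z$, which is nuclear. The inductive limit $\mathcal A=\overline{\bigcup_F\mathcal A_F}$ is also nuclear, and it contains all the $p_{ab}$ and $u_{e,f}$.

For a free ultrafilter $\omega$ on $\mathbb N$, define
$$\operatorname{Tr}(x)=\lim_{N\to\omega}\frac1{2N}\sum_{a,b}\ \sum_{I\in\mathcal I_{ab},\ I\subset[-N,N]}\langle I|x|I\rangle\qquad(x\in\mathcal A).$$
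This is a positive functional of norm at most $(\sum_a\mu(a))^2<\infty$. If $x,y\in\mathcal A_F$ have finite propagation, the terms in the sum for $xy-yx$ cancel, except for a bounded number near $\pm N$. Hence $\operatorname{Tr}$ is a trace. We have $\operatorname{Tr}(p_{ab})=\mu(a)\mu(b)$, and (C1) follows from $\sum\mu(a)^2=1$.

The GNS closure of $\mathcal A$ is a finite injective von Neumann algebra. The von Neumann subalgebra generated by the images of the $p_{ab}$ and $u_{e,f}$ is the range of a conditional expectation, so it is injective too. It has separable predual. By Connes's theorem [Co] it is hyperfinite, and therefore has a trace-preserving embedding in $Q$. Relations (C2) and (C3) involve only finite sums, so they hold for the images. ∎

## 6. The standard invariant

We use two known facts about the free orthogonal quantum group. An *orthogonal model of size $\ell$* is a unitary $v\in M_\ell(M_d(\mathbb C))$ with self-adjoint entries, for some $d$. Its $r$-th tensor power $v^{\otimes r}$ has entries $v_{i_1j_1}\cdots v_{i_rj_r}$.

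For a noncrossing pairing $\pi$ of $r$ input and $r'$ output points, define $T_\pi:(\mathbb C^\ell)^{\otimes r}\to(\mathbb C^\ell)^{\otimes r'}$ as follows. An entry of $T_\pi$ is $1$ if all paired indices agree, and $0$ otherwise.

**(O1)** *Let $\ell\geq4$. If a scalar matrix $T$ satisfies $v^{\otimes r'}T=Tv^{\otimes r}$ for every orthogonal model $v$ of size $\ell$, then $T$ is a linear combination of the $T_\pi$.*

Indeed, orthogonal models are the finite-dimensional $*$-representations of the Hopf $*$-algebra of $O_\ell^+$. These separate its points, by Chirvasitu [Ch]. So $T$ is an intertwiner for $O_\ell^+$, and such intertwiners are spanned by the $T_\pi$, by Banica [Ba]. By continuity, it suffices to test a countable dense set of models for each $d$.

**(O2)** *For fixed $r,r'$, the $T_\pi$ are linearly independent already when $\ell=2$* [Ba]. Hence a linear combination of them is determined by its entries with all indices in $\{1,2\}$.

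Let $c$ be a vertex, and let $v$ be an orthogonal model indexed by the loops at $c$. In $B(\ell^2V)\otimes M_d$, with the normalized trace on $M_d$, modify the trivial connection by setting
$$u_{e,f}=E_{cc}\otimes v_{fe}\qquad\text{for loops }e,f\text{ at }c.$$
This is again a connection. Take a convex combination of the connection of Proposition 5.1 with these connections, for all $c$ and for a countable set of models sufficient for (O1).

**Proposition 6.1.** *The flat elements of $G_k$ for this convex combination are exactly the elements of $TL_k:=\operatorname{Alg}(1,\mathsf e_1,\dots,\mathsf e_{k-1})$, where $TL_0=TL_1=\mathbb C$.*

*Proof.* Elements of $TL_k$ are flat, by Step 2 in the proof of Proposition 2.2. Conversely, let $y\in G_k$ be flat.

The *$c$-shape* of a path is obtained by replacing each loop at $c$ by a blank. Consider the block of $y$ indexed by two given $c$-shapes. For the connection attached to $(c,v)$, equation (2.3) says that this block intertwines the corresponding tensor powers of $v$. By (O1):

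$(*)$ *Each block of $y$ indexed by two $c$-shapes is a linear combination of the $T_\pi$.*

In the rest of the proof, $u$ denotes the connection of Proposition 5.1. A *loop path* is a path consisting entirely of loops.

*Step 1: loop paths.* By $(*)$, the block of $y$ on the loop paths at $a$ has the form $\sum_\pi\kappa_\pi(a)T_\pi$. For a word $x\in\{1,2\}^k$, let $x_a$ be the corresponding path of spare loops at $a$. Apply (2.3) with $\gamma=x_a$ and $\gamma'=x'_b$. By Proposition 5.1(3), it becomes
$$y_{x'_a,x_a}\,p_{ab}=y_{x'_b,x_b}\,p_{ab}.$$
Since $p_{ab}\ne0$, (O2) shows that $\kappa_\pi(a)=\kappa_\pi$ does not depend on $a$.

Write the diagram $\pi$ as a product of Temperley–Lieb generators that forms no closed strings. Let $D_\pi\in TL_k$ be the corresponding product of the $\delta\mathsf e_j$. Every string reaches the boundary, so an entry of $D_\pi$ between loop paths at $a$ involves only intermediate paths made of loops at $a$. Loops have weight $1$, so this block of $D_\pi$ is $T_\pi$.

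Subtracting $\sum_\pi\kappa_\pi D_\pi$ from $y$, we may assume that $y$ vanishes on all pairs of loop paths. We must show that $y=0$.

*Step 2: paths made of links and spare loops.* Let $\gamma,\eta$ be two such paths with the same source and the same target. Flatness and (2.2) give, for any $b$,
$$y_{\gamma\eta}\,p_{t(\gamma),b}=\sum_{t(\gamma')=t(\eta')=b}u_{\gamma,\gamma'}^*\;y_{\gamma'\eta'}\;u_{\eta,\eta'}.$$
By Proposition 5.1(2) and (3), only loop paths $\gamma',\eta'$ can contribute. For these $y_{\gamma'\eta'}=0$. Hence $y_{\gamma\eta}=0$.

*Step 3: arbitrary paths.* We use induction on the number of vertices at which $\gamma$ or $\eta$ uses a non-spare loop. Step 2 is the case where this number is zero. Otherwise choose such a vertex $c$, and consider the block of $y$ indexed by the $c$-shapes of $\gamma$ and $\eta$. By induction, its entries vanish whenever all blanks are filled with spare loops. By $(*)$ and (O2), the whole block vanishes. Thus $y_{\gamma\eta}=0$. ∎

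**Proof of the Theorem.** Given $\lambda\ge10^4$, put $\delta=\sqrt\lambda$ and form the graph of Section 3. By Proposition 6.1, it carries a connection whose flat elements in $G_k$ are exactly $TL_k$. Proposition 2.2 then gives an inclusion of hyperfinite II$_1$ factors of index $\delta^2=\lambda$ with $M_0'\cap M_k=TL_k$ for all $k$. ∎

## References

[Ba] T. Banica, *Théorie des représentations du groupe quantique compact libre O(n)*, C. R. Acad. Sci. Paris Sér. I 322 (1996), 241–244.

[Bi] D. Bisch, *An example of an irreducible subfactor of the hyperfinite II₁ factor with rational, noninteger index*, J. Reine Angew. Math. 455 (1994), 21–34.

[BC] D. Bisch and J. Cáceres, *New hyperfinite subfactors with infinite depth*, arXiv:2509.00227.

[BN] D. Bisch and R. Nicoara, *Subfactor symmetries of real Hadamard matrices*, arXiv:2611.25616.

[BH] M. Brannan and R. Hernández Palomares, *Quantum graphs, subfactors and tensor categories I*, arXiv preprint, September 2024.

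[Ch] A. Chirvasitu, *Residually finite quantum group algebras*, J. Funct. Anal. 268 (2015), 3508–3533.

[Co] A. Connes, *Classification of injective factors*, Ann. of Math. 104 (1976), 73–115.

[EK] D. E. Evans and Y. Kawahigashi, *Quantum Symmetries on Operator Algebras*, Oxford University Press, 1998.

[GHJ] F. Goodman, P. de la Harpe and V. F. R. Jones, *Coxeter Graphs and Towers of Algebras*, Springer, 1989.

[J] V. F. R. Jones, *Index for subfactors*, Invent. Math. 72 (1983), 1–25.

[K] K. Kitamura, *Classifiable C\*-algebras have quantum symmetries*, arXiv:2609.16999.

[N] R. Nicoara, *Intersections of standard invariants of commuting square subfactors*, arXiv:2612.06034.

[NP] R. Nicoara and S. Popa, *Rigidity phenomena for weighted graphs of commuting-square subfactors*, arXiv:2612.02129.

[P1] S. Popa, *Markov traces on universal Jones algebras and subfactors of finite index*, Invent. Math. 111 (1993), 375–405.

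[P2] S. Popa, *W\*-representations of subfactors and restrictions on the Jones index*, Enseign. Math. 69 (2023), 149–215.

[Sch] J. K. Schou, *Commuting squares and index for subfactors*, Ph.D. thesis, 1990, arXiv:1304.5907.

[SU] D. Shlyakhtenko and Y. Ueda, *Irreducible subfactors of $L(\mathbb F_\infty)$ of index $\lambda>4$*, J. Reine Angew. Math. 548 (2002), 149–166.

[St] H. Stojanovic, *New examples of irreducible subfactors of the hyperfinite II₁ factor with rational, non-integer index*, Ph.D. thesis, Vanderbilt University, 2021.

[W] H. Wenzl, *Hecke algebras of type $A_n$ and subfactors*, Invent. Math. 92 (1988), 349–383.
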